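\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint,enumerate}
\usepackage[margin=2.4cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\ep}{\varepsilon}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bc}{\mathbf c}
\newcommand{\bj}{\mathbf j}
\newcommand{\bV}{\mathbf V}
\newcommand{\bU}{\mathbf U}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bA}{\mathbf A}
\newcommand{\bG}{\mathbf G}
\newcommand{\bs}{\boldsymbol\sigma}
\newcommand{\bphi}{\boldsymbol\varphi}
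\newcommand{\bpsi}{\boldsymbol\psi}
\newcommand{\mt}{\mathcal T^3}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\mathrm d}
\newcommand{\dt}{\,\mathrm dt}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title{Heat conducting compressible fluids regularised by transport noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the three-dimensional Navier--Stokes--Fourier system for an ideal gas with general temperature dependent viscosities and heat conductivity. We exhibit a one-parameter family of smooth transport noises such that, for arbitrarily large smooth data without vacuum, the solution is global and smooth with probability close to one once the parameter is large. The noise changes neither the conservation laws nor the entropy balance, and it has two components. The large-scale component mixes the conserved quantities. The small-scale component yields a maximum principle and a continuity estimate for velocity and temperature, which take the place of the De Giorgi--Nash theory for this quasilinear system. The density is not smoothed by either component. We bound it by transforming the equations with the stochastic flow and analysing the effective viscous flux with coefficients frozen in time, separately on each length scale.
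\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with a viscous and heat conducting gas that is stirred by a random velocity field. The gas fills the torus $\mt=(\R/2\pi\mathbb Z)^3$. Its density $\vr$, velocity $\bu$ and temperature $\vt$ satisfy the Navier--Stokes--Fourier system
\begin{align}
\dd\vr+\Div(\vr\bu)\dt&=\sum_k\Div(\vr\bs_k)\circ\dd W_k,\label{e1}\\
\dd(\vr\bu)+\Div(\vr\bu\otimes\bu-\mathbb T)\dt&=\sum_k\Div(\vr\bu\otimes\bs_k)\circ\dd W_k,\label{e2}\\
\dd E+\Div\big(E\bu-\mathbb T\bu-\kappa(\vt)\nabla\vt\big)\dt&=\sum_k\Div(E\bs_k)\circ\dd W_k.\label{e3}
\end{align}
The $\bs_k$ are finitely many smooth solenoidal vector fields, the $W_k$ are independent Brownian motions, and $\circ$ denotes Stratonovich integration. With the specific heat normalised to one, the energy, the stress and the pressure are
\[
E=\vr\big(\vt+\tfrac12|\bu|^2\big),\qquad \mathbb T=\mathbb S(\vt,\nabla\bu)-p\,\mathbb I,\qquad p=(\gamma-1)\vr\vt,
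\]
where $\mathbb S(\vt,\nabla\bu)=\mu(\vt)(\nabla\bu+\nabla\bu^\top)+\lambda(\vt)\Div\bu\,\mathbb I$. We assume only that
\begin{equation}\label{hyp}
\gamma>1,\qquad \mu,\lambda,\kappa\in C^\infty(0,\infty),\qquad \mu>0,\quad \kappa>0,\quad 3\lambda+2\mu\ge0 .
\end{equation}
This includes constant coefficients and the Chapman--Enskog laws, for instance $\mu,\kappa\sim\sqrt\vt$ with vanishing bulk viscosity for hard spheres.

Without noise, smooth solutions exist for a short time \cite{Na62}. Global solutions are known for data that are close to equilibrium in a suitable sense \cite{MN,Ho97,HL}. For large data, global regularity is a long-standing problem, and in the barotropic case smooth solutions can implode \cite{MRRS}, also on the torus \cite{CGSS}. The theory of weak solutions \cite{Li,FNP} has been extended to heat conducting fluids \cite{FN}, but it requires additional pressure components and does not cover the law $p=(\gamma-1)\vr\vt$.

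\subsubsection*{Regularisation by noise}
Since \cite{FGP} it has been asked for which equations of fluid mechanics a transport noise can prevent singularities. Building on the scaling limit of Galeati \cite{Ga}, Flandoli and Luo \cite{FL} obtained global solutions, with high probability, for the incompressible Navier--Stokes equations with a noise that transports the vorticity. Agresti treated a noise that transports the velocity, first with a small hyperviscosity \cite{Ag1} and recently without it \cite{Ag2}. These equations are semilinear and parabolic.

\subsubsection*{Compressible fluids with transport noise}
Weak martingale solutions of the barotropic system were constructed in \cite{BFHZ} for constant fields $\bs_k$, and by Breit, Feireisl, Hofmanov\'a and Mucha \cite{BFHM} for space-dependent ones. Measure-valued solutions of the Euler system are studied in \cite{BBM}, and local solutions of a free boundary problem in \cite{DHZ}. We know of no global existence result for \eqref{e1}--\eqref{e3} with large data, for either weak or strong solutions. Two features of the system stand in the way.
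\begin{itemize}
\item The equations for $(\bu,\vt)$ form a quasilinear system whose source $\mathbb S:\nabla\bu$ is quadratic in the gradient. Neither an upper bound nor a modulus of continuity for $(\bu,\vt)$ is available. Fast mixing alone does not remove this difficulty, since it turns the kinetic energy into heat within a very short time.
\item The density is transported and never smoothed. Its gradient grows faster when the noise is stronger, so only pointwise bounds on $\vr$ may enter the estimates.
\end{itemize}

We show that a suitable noise nevertheless produces global smooth solutions with high probability, see Theorem \ref{main}. The starting point is the method of \cite{BFHM}. There the noise is removed by composition with its flow, as in \cite{HLP}. The resulting coefficients cannot be differentiated in time, and the effective viscous flux is therefore analysed with test functions whose coefficients are frozen on short time intervals. In \cite{BFHM} this gives compactness of the density. We let the freezing time depend on the length scale of the test function. The errors then become summable over all scales, and we obtain a bound for the time integral of the flux along \emph{every} particle path. This controls $\vr$ from above and from below.

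The argument requires velocity and temperature to be bounded, continuous on a known scale, and quickly decaying. We obtain these properties from a noise with two scales. The strong large-scale part gives the decay. The weaker small-scale part acts on all conserved quantities as one and the same scalar diffusion, which dominates the physical one. The system inherits from it an approximate maximum principle and a decay of oscillations, down to a scale on which it is close to a linear system.

Several tools are adapted from elsewhere. Negative Sobolev norms serve as Lyapunov functions for transport noise in \cite{CM,CDG,GGM}, and the evolution of the spectrum on the torus is used in \cite{LTZ}. Subtracting from $\bu$ a field that balances the pressure is a device from the regularity theory of compressible flows, see \cite{Ho95,SWZ}. The iteration in Section \ref{s3} follows the pattern of partial regularity theory \cite{GS} and of the compactness method \cite{AL}. The one in Section \ref{s5} follows large-scale regularity theory in homogenisation \cite{AL,AS}. The use of the entropy of a fundamental solution goes back to \cite{Na58}.

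The paper is organised as follows. Section \ref{s2} introduces the noise and the flow transformation and states the main result. Section \ref{s3} contains the pathwise regularity theory for the transformed system. The large-scale noise is exploited in Section \ref{s4} and the small-scale noise in Section \ref{s5}. In Section \ref{s6} we estimate the effective viscous flux and complete the proof.

\section{Problem formulation and main results}\label{s2}

\subsection{The noise}
For $N\ge1$ let $\mathcal K_N=\{a\in\mathbb Z^3:0<|a|\le N\}$. For $a\in\mathcal K_N$ choose an orthonormal basis $\mathbf e_{a,1},\mathbf e_{a,2}$ of $a^\perp$, and let $(\bQ^N_k)_k$ be the list of the fields
\[
(3/\#\mathcal K_N)^{1/2}\,\mathbf e_{a,j}\cos(a\cdot x),\qquad (3/\#\mathcal K_N)^{1/2}\,\mathbf e_{a,j}\sin(a\cdot x),\qquad a\in\mathcal K_N,\ j=1,2 .
\]
They are solenoidal, $\bQ_k^N\cdot\nabla\bQ_k^N=0$, and $\sum_k\bQ^N_k\otimes\bQ^N_k=2\mathbb I$ by the symmetries of the lattice. We write $\|\cdot\|_q$ for the norm of $L^q$. The inequalities of Bessel and Minkowski give
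\begin{equation}\label{bessel}
\sum_k\Big(\int_{\mt}\bQ_k^N\cdot\mathbf f\Big)^2\le C\min\big\{N^{-3}\|\mathbf f\|_2^2,\ \|\mathbf f\|_1^2\big\}.
\end{equation}
Let $N_0$ be the absolute constant of Lemma \ref{mix} below. Given a large parameter $\nu$, we set
\begin{equation}\label{noise}
\delta=10^{-4},\quad \ep=\nu^{-\delta},\quad N=\nu^{3/4},\qquad
(\bs_k)_k=\big(\nu^{1/2}\bQ_k^{N_0}\big)_k\cup\big(\ep^{-1/2}\bQ_k^{N}\big)_k .
\end{equation}
We call the two lists the large-scale and the small-scale noise. Their It\^o--Stratonovich corrections are $\nu\Delta$ and $\ep^{-1}\Delta$.

\subsection{The concept of solution}
Fix a stochastic basis which satisfies the usual conditions and carries the $W_k$. The initial data are deterministic and smooth, with $\vr_0,\vt_0>0$.

\begin{Definition}
A \emph{smooth solution} consists of a stopping time $T^*>0$ and an adapted process $(\vr,\bu,\vt)$ with paths in $C([0,T^*);C^\infty(\mt))$, such that $\vr,\vt>0$ and the time integrated form of \eqref{e1}--\eqref{e3} holds at every $x\in\mt$. It is \emph{maximal} if, almost surely on $\{T^*<\infty\}$,
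\begin{equation}\label{blow}
\sup_{t<T^*}\big(\|(\vr,\bu,\vt)\|_{W^{4,2}}+\|1/\vr\|_\infty+\|1/\vt\|_\infty\big)=\infty .
\end{equation}
\end{Definition}

We combine \eqref{e2} and \eqref{e3} by means of
\[
\bV=\big(\bu,\ \vt+\tfrac12|\bu|^2\big)\in\R^4,\qquad \mathcal J=\big(\mathbb T,\ \mathbb T\bu+\kappa\nabla\vt\big).
\]
Thus $\vr\bV$ is conserved, with flux $\vr\bV\otimes\bu-\mathcal J$. Let $(\bar\vr,\bar\bu,\bar\vt)$ be the constant state with the same total mass, momentum and energy as the data, and let $\bar\bV$ be the corresponding value of $\bV$.

\subsection{Flow transformation}
The equation $\dd\bphi_t=-\sum_k\bs_k(\bphi_t)\circ\dd W_k$, $\bphi_0=\mathrm{id}$, generates a flow of smooth measure preserving diffeomorphisms \cite{Ku}. We put $\bphi_{s,t}=\bphi_t\circ\bphi_s^{-1}$ for $s,t$ in either order. The flow of the large-scale noise alone is denoted by $\bpsi_t$ and $\bpsi_{s,t}$. For $t<0$ both flows are the identity, and the solution is extended by its initial value.

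By the It\^o--Wentzell formula, a balance law
\begin{equation}\label{law}
\dd g+(\Div J+\mathfrak s)\dt=\sum_k\bs_k\cdot\nabla g\circ\dd W_k
\end{equation}
between smooth fields is equivalent to
\begin{equation}\label{tlaw}
\partial_t\tilde g+\Div(\bA\tilde J)+\tilde{\mathfrak s}=0,\qquad \tilde g(t)=g(t)\circ\bphi_{s,t},\quad \bA=(\nabla\bphi_{s,t})^{-1}.
\end{equation}
One first obtains this for $s=0$. Any other $s$ amounts to a time independent change of variables, so $s$ may be chosen pathwise.

\begin{Lemma}
There is a unique maximal smooth solution.
\end{Lemma}

\begin{proof}
Transform the system with $s=0$ and divide the equations for velocity and temperature by the density. The result is a scalar transport equation coupled to a strongly parabolic system, with coefficients that are smooth in space and continuous in time. The classical iteration for such systems \cite{VH} solves the linear transport equation and the linear parabolic system with coefficients taken from the previous step. On a time interval controlled by the quantity in \eqref{blow} and by the flow, the iterates are bounded in $C_tW^{m,2}\times(C_tW^{m,2}\cap L^2_tW^{m+1,2})$ for every $m\ge4$, and they contract in the corresponding norm with $m=0$. These energy estimates involve only spatial derivatives of the coefficients, so they apply to each path. The iterates depend measurably on the past of the flow. Hence the solution is adapted and can be transformed back.
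\end{proof}

\subsection{Main result}

\begin{Theorem}\label{main}
Assume \eqref{hyp} and let $R,D\ge1$. There are $\nu_0,c>0$ with the following property. Let the noise be given by \eqref{noise} with $\nu\ge\nu_0$, and let the smooth initial data satisfy
\[
\|(\vr_0,\bu_0,\vt_0)\|_{C^1(\mt)}\le R,\qquad \vr_0\ge R^{-1},\qquad\vt_0\ge R^{-1}.
\]
Then, with probability at least $1-\nu^{-D}$, the maximal smooth solution of \eqref{e1}--\eqref{e3} is global, that is $T^*=\infty$, and
\begin{enumerate}[{\rm(a)}]
\item $\dist\big(\bV(t,x),\conv\bV_0(\mt)\big)\le\ep^{1/5}$ for all $t\ge0$ and $x\in\mt$;
\item $\|\bu(t)-\bar\bu\|_\infty+\|\vt(t)-\bar\vt\|_\infty\le e^{-c\nu t}$ for all $t\ge\nu^{-9/10}$;
\item $\|\log(\vr(t)/\bar\vr)\|_\infty\le\big(\|\log(\vr_0/\bar\vr)\|_\infty+\ep^{1/5}\big)e^{-ct}$ for all $t\ge0$.
\end{enumerate}
\end{Theorem}

\begin{Remark}
As in \cite{FL,Ag1}, the strength of the noise depends on the size of the data. Nothing is claimed for the deterministic system. If the equations for all $\nu\in\mathbb N$ are posed on one probability space, the Borel--Cantelli lemma shows that, for given data, the solution is almost surely global for all but finitely many $\nu$.
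\end{Remark}

\subsection{Reduction to a stopped problem}
We may assume $\bar\bu=0$. Indeed, a Galilean transformation replaces $\bs_k(x)$ by $\bs_k(x+t\bar\bu)$. This is undone by a deterministic rotation of the increments of each pair of Brownian motions belonging to a cosine and a sine. The transformation acts affinely on $\bV$ and changes $R$ by a bounded factor.

From now on $\nu$ is large. The constants $c,C$, and those implicit in $\lesssim$, depend only on $R,\gamma,\mu,\lambda,\kappa$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(\nu^{-D})$ for every $D$, uniformly in the data. We set
\[
t_*=\nu^{-9/10},\quad \Lambda=N^2/\ep,\quad r=\ep/N,\quad r_n=re^{-n},\quad \alpha_n=(\Lambda r_n^2)^{1/4}=\ep^{1/4}e^{-n/2}\qquad(n\in\mathbb N_0).
\]
Note that $\sum_k\|\nabla^j\bs_k\|_\infty^2\lesssim\Lambda N^{2j-2}$ for $j=1,2,3$.

\begin{Lemma}\label{flow}
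W.o.p.\ we have, for all $n\in\mathbb N_0$,
\begin{align}
\|\nabla\bphi_{s,t}-\mathbb I\|_\infty+N^{-1}\|\nabla^2\bphi_{s,t}\|_\infty&\lesssim(\Lambda|t-s|)^{1/4}&&\text{if } s,t\le n+2,\ |t-s|\le r_n^2,\label{F1}\\
\|\nabla\bpsi_{s,t}-\mathbb I\|_{C^1}&\lesssim\nu^{-1/12}&&\text{if } s,t\le2,\ |t-s|\le3\nu^{-4/3},\label{F2}\\
\|\bphi_{s,t}-\bpsi_{s,t}\|_\infty&\lesssim N^{-1}&&\text{if } s,t\le2,\ |t-s|\le r^2.\label{F3}
\end{align}
\end{Lemma}

\begin{proof}
Measure lengths in units of $N^{-1}$, and let $\Lambda h\le1$. Apply the Burkholder--Davis--Gundy and Gronwall inequalities to the differentiated flow equation. For every $q\ge2$ and fixed $s_0,x$ this gives
\[
\mathbb E\sup_{s_0\le t\le s_0+2h}|\nabla^j(\bphi_{s_0,t}-\mathrm{id})(x)|^q\le C_q(\Lambda h)^{q/2},\qquad j=1,2,3.
\]
Now use Sobolev's embedding on each of $O(N^3)$ unit balls. It follows that, for $s=s_0$, the left-hand side of \eqref{F1} exceeds $(\Lambda h)^{1/4}$ somewhere on $[s_0,s_0+2h]$ with probability at most $C_qN^3(\Lambda h)^{q/4}$. We sum over $s_0\in h\mathbb N_0\cap[0,n+2]$, over dyadic $h\le2r_n^2$, and over $n$. Since $\Lambda r_n^2=\ep e^{-2n}$, the sum is $O(\nu^{-D})$ for large $q$. General $s,t$ are reached through $\bphi_{s,t}=\bphi_{s_0,t}\circ\bphi_{s_0,s}^{-1}$, with $h$ comparable to $|t-s|$.

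The same argument, with $(\nu,1)$ in place of $(\Lambda,N)$, proves \eqref{F2}. Finally, in the original units, the same two inequalities bound the $q$-th moment of $\sup_{s_0\le t\le s_0+2r^2}|\bphi_{s_0,t}(x)-\bpsi_{s_0,t}(x)|$ by $C_q(r^2/\ep)^{q/2}=C_q\ep^{q/2}N^{-q}$. A union bound over $s_0\in r^2\mathbb N_0\cap[0,2]$ and over an $N^{-1}$-net of points $x$, together with \eqref{F1} and \eqref{F2}, gives \eqref{F3}.
\end{proof}

All pathwise statements below refer to the event of Lemma \ref{flow}. We use the cylinders that move with the noise,
\[
\mathcal C_\ell(t_0,x_0)=\big\{(t,\bphi_{t_0,t}(x)):\ t_0-\ell^2\le t\le t_0,\ |x-x_0|\le\ell\big\}.
\]
Let $M=10R^3$, and let $\omega_0>0$ be the constant fixed in the proof of Proposition \ref{reg}. We define the stopping time $\tau$ as the first time $t<T^*$ at which one of the conditions
\begin{equation}\label{boot}
M^{-1}<\vr,\vt<M,\qquad|\bu|<M,\qquad\sup_{x}\osc_{\mathcal C_r(t,x)}\bV<\omega_0
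\end{equation}
fails, and as $T^*$ if there is no such time. The remaining sections show that w.o.p.\ $\tau=\infty$.

\section{The transformed system}\label{s3}

The estimates of this section are pathwise, and they use no modulus of continuity of the density.

\subsection{A linear system with rough density}
Let $P_\ell=(-\ell^2,0]\times B_\ell$, and let $|z|=|t|^{1/2}+|x|$ for $z=(t,x)$. For a number $\vt_*\in[M^{-1},M]$ and $\bv=(\bv',v_4)$ we define
\[
\mathbb A_0\nabla\bv=\big(\mathbb S(\vt_*,\nabla\bv'),\ \kappa(\vt_*)\nabla v_4\big).
\]
This tensor is symmetric and non-negative. For periodic or compactly supported fields, integration by parts gives Korn's inequality
\begin{equation}\label{korn}
\int|\nabla\bw|^2\le\frac12\int\Big|\nabla\bw+\nabla\bw^\top-\frac23\Div\bw\,\mathbb I\Big|^2 .
\end{equation}
Hence $\int\mathbb A_0\nabla\bv:\nabla\bv\ge c\int|\nabla\bv|^2$ for such fields.

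\begin{Lemma}\label{lin}
There is $\omega_1>0$ with the following property. Let $\eta$ and $\bv$ be Lipschitz functions on $P_1$, with $M^{-1}\le\eta\le M$, that satisfy
\begin{equation}\label{linsys}
\partial_t\eta+\Div\bj=0,\qquad\eta\partial_t\bv+\bj\cdot\nabla\bv=\Div(\mathbb A\nabla\bv+\mathbf f),
\end{equation}
where $|\bj|+|\mathbb A-\mathbb A_0|\le\omega_1$. Put $\mathcal N=\inf_{\bc}\|\bv-\bc\|_{L^2(P_1)}+\|\mathbf f\|_\infty$.
\begin{enumerate}[{\rm(i)}]
\item We have $|\bv(z)-\bv(z')|\lesssim\mathcal N|z-z'|^{1/2}$ for $z,z'\in P_{1/2}$.
\item If also $|\mathbb A(z)-\mathbb A_0|\lesssim|z|^{1/2}$, then for each $\ell\le\frac12$ there is a matrix $\mathbb M_\ell$ with
\[
|\mathbb M_\ell|+\fint_{P_\ell}|\nabla\bv|\lesssim\mathcal N\log\frac1\ell,\qquad
\fint_{B_\ell}|\bv(0,x)-\bv(0,0)-\mathbb M_\ell x|\,\dd x\lesssim\mathcal N\ell .
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
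During the proof we allow an additional source $\mathbf g$ in the equation for $\bv$.

\emph{Step 1: energy inequality.} Multiply by $\zeta^2\bv$, where $\zeta$ is a cut-off function. The equation for $\eta$ and the coercivity of $\mathbb A_0$, applied to $\zeta\bv$, give
\begin{equation}\label{cacc}
\sup_{-1/4<t\le0}\int_{B_{1/2}}|\bv|^2+\int_{P_{1/2}}|\nabla\bv|^2\lesssim\int_{P_1}\big(|\bv|^2+|\mathbf f|^2+|\mathbf g|^2\big).
\end{equation}

\emph{Step 2: the frozen system.} Suppose that $\eta=\eta(x)$ is merely measurable, that $\eta\partial_t\bv=\Div(\mathbb A_0\nabla\bv)$ in $P_{1/2}$, and that $\|\bv\|_{L^2_tW^{1,2}_x}\lesssim1$. Time mollifications of $\bv$ and their time derivatives solve the same system. Testing with $\zeta^2\partial_t\bv$ bounds $\partial_t\bv$ locally in $L^2$ in terms of $\nabla\bv$. Alternating this with the energy inequality, we bound $\partial_t\bv$ and $\partial_t^2\bv$ in $L^\infty_tW^{1,2}_x(P_{3/8})$, and so in $L^\infty_tL^6_x$. Elliptic regularity then bounds $\bv$ and $\partial_t\bv$ in $L^\infty_tW^{2,6}_x(P_{1/4})$. Since $W^{2,6}\subset C^{1,1/2}$, the affine function $\mathbf a(x)=\bv(0,0)+\nabla\bv(0,0)x$ satisfies
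\[
|\mathbf a(0)|+|\nabla\mathbf a|\le C_1,\qquad|\bv-\mathbf a|\le C_1\beta^{3/2}\ \text{ on }P_\beta\quad\text{for }\beta\le\tfrac14 .
\]
We fix $\beta$ such that $C_1\beta^{1/2}\le\frac14$.

\emph{Step 3: one step.} We claim that there is $\omega_2>0$ such that, if $\fint_{P_1}|\bv|^2\le1$ and $|\bj|,|\mathbb A-\mathbb A_0|,|\mathbf f|,|\mathbf g|\le\omega_2$, then some affine $\mathbf a(x)$ satisfies
\begin{equation}\label{onestep}
|\mathbf a(0)|+|\nabla\mathbf a|\le C_1,\qquad\Big(\fint_{P_\beta}|\bv-\mathbf a|^2\Big)^{1/2}\le\frac\beta2 .
\end{equation}
Otherwise there are counterexamples $(\eta_m,\bv_m)$ with $\omega_2\to0$. Along a subsequence the numbers $\vt_*$ converge, $\eta_m\rightharpoonup\eta$ weakly-$*$ with $\partial_t\eta=0$, and $\bv_m\rightharpoonup\bv$ in $L^2_tW^{1,2}_x(P_{1/2})$ by \eqref{cacc}. The time derivatives of $\eta_m$ and $\eta_m\bv_m$ are bounded in $L^2_tW^{-1,2}_x$. By the Aubin--Lions lemma both sequences are precompact in that space. Therefore $\eta_m\bv_m\rightharpoonup\eta\bv$, and $\int\zeta\eta_m|\bv_m|^2\to\int\zeta\eta|\bv|^2$ for $\zeta\in C_c^\infty(B_{1/2})$. Expanding the square, we find $\int\zeta\eta_m|\bv_m-\bv|^2\to0$. So $\bv_m\to\bv$ in $L^2(P_\beta)$. The limit solves the system of Step 2, which is a contradiction.

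\emph{Step 4: iteration.} Let $\mathbf a_0$ be the mean of $\bv$. Given an affine function $\mathbf a_k$, put
\[
e_k=\beta^{-k}\Big(\fint_{P_{\beta^k}}|\bv-\mathbf a_k|^2\Big)^{1/2},\qquad d_k=\sup_{P_{\beta^k}}|\mathbb A-\mathbb A_0|+\beta^k\omega_1 .
\]
The function $\bv_k=\beta^{-k}(\bv-\mathbf a_k)(\beta^{2k}t,\beta^kx)$ solves a system of the same form. Its drift is $\beta^k\bj$, and its data are $\mathbf f+(\mathbb A-\mathbb A_0)\nabla\mathbf a_k$ and $\mathbf g=-\beta^k\bj\cdot\nabla\mathbf a_k$. Apply \eqref{onestep} to $\bv_k/n_k$, where $n_k=e_k+C(\mathcal N+d_k|\nabla\mathbf a_k|)$. We obtain $\mathbf a_{k+1}$ with
\[
e_{k+1}\le\tfrac12n_k,\qquad\beta^{-k}|\mathbf a_{k+1}(0)-\mathbf a_k(0)|+|\nabla\mathbf a_{k+1}-\nabla\mathbf a_k|\le C_1n_k .
\]
Consequently $q_k=|\nabla\mathbf a_k|+2C_1e_k$ satisfies $q_{k+1}\le(1+Cd_k)q_k+C\mathcal N$.

If $\omega_1$ is small, then $q_k\lesssim\mathcal N\beta^{-k/2}$. The $L^2$ mean oscillation of $\bv$ on $P_{\beta^k}$ is therefore $\lesssim\mathcal N\beta^{k/2}$. The same holds around every point of $P_{1/2}$, and Campanato's criterion gives (i).

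In case (ii) we have $d_k\lesssim\beta^{k/2}$. Hence $q_k\lesssim(k+1)\mathcal N$ and $e_{k+1}\le\frac12e_k+C\mathcal N$. It follows that $n_k\lesssim\mathcal N$ and $|\mathbf a_k(0)-\bv(0,0)|\lesssim\mathcal N\beta^k$. For $\beta^{k+1}<2\ell\le\beta^k$ we take $\mathbb M_\ell=\nabla\mathbf a_k$ and apply \eqref{cacc} to $\bv_k$.
\end{proof}

\subsection{Local regularity}
We write $\bU=(\bu,\vt)$ and
\[
\mathcal N_n(t)=r_n+\sup_{x}\inf_{\bc}\Big(\fint_{\mathcal C_{r_n}(t,x)}|\bV-\bc|^2\Big)^{1/2}.
\]

\begin{Proposition}\label{reg}
Let $0\le t_0<\tau$, $t_0\le n+1$, $x_0\in\mt$ and $\ell\le r_n/2$. Put $\mathcal N=\mathcal N_n(t_0)$. Then there is a matrix $\mathbb M$ such that
\begin{gather}
\osc_{\mathcal C_\ell(t_0,x_0)}\bV\lesssim\mathcal N\Big(\frac\ell{r_n}\Big)^{1/2},\qquad
|\mathbb M|+\fint_{\mathcal C_\ell(t_0,x_0)}|\nabla\bV|\lesssim\frac{\mathcal N}{r_n}\log\frac{r_n}\ell,\label{R1}\\
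\fint_{B_\ell(x_0)}|\bU(t_0,x)-\bU(t_0,x_0)-\mathbb M(x-x_0)|\,\dd x\lesssim\mathcal N\frac{\ell}{r_n}.\label{R2}
\end{gather}
\end{Proposition}

\begin{proof}
Let $(\bu_*,\vt_*)=\bU(t_0,x_0)$. The function $\bv=(\bu,\vt+\frac12|\bu-\bu_*|^2)$ is an invertible affine function of $\bV$. So $\vr\bv$ is conserved, and the role of $\mathcal J$ is played by
\[
\big(\mathbb T,\ \mathbb T(\bu-\bu_*)+\kappa\nabla\vt\big),\qquad\text{where}\quad\nabla\vt=\nabla v_4-\nabla\bu^\top(\bu-\bu_*).
\]
Apply \eqref{tlaw} with $s=t_0$ and rescale $\mathcal C_{r_n}(t_0,x_0)$ to $P_1$. By \eqref{F1} we obtain \eqref{linsys} with
\[
|\bj|+|\mathbf f|\lesssim r_n,\qquad|\mathbb A-\mathbb A_0|\lesssim|\bV-\bV(t_0,x_0)|+\alpha_n|t|^{1/4}.
\]
Here $\mathbf f$ contains the pressure. Where the original time is negative, \eqref{linsys} holds with $\bj=0$, $\mathbb A=\mathbb A_0$ and $\mathbf f=-\mathbb A_0\nabla\bv=O(r_n)$.

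We fix $\omega_0$ so small that \eqref{boot} implies the smallness hypothesis of Lemma \ref{lin} for large $\nu$. Part (i) gives the first bound in \eqref{R1}, and this bound implies the hypothesis of part (ii). Part (ii) gives the remaining assertions with $\bv$ in place of $\bU$. Finally, $|\bv-\bU|=\frac12|\bu-\bu_*|^2\lesssim\mathcal N\ell/r_n$ on $B_\ell(x_0)$, because $\mathcal N\lesssim1$.
\end{proof}

\subsection{Continuation}

\begin{Proposition}\label{cont}
It is impossible that $\tau=T^*<\infty$.
\end{Proposition}

\begin{proof}
Suppose that $\tau=T^*<\infty$. In this proof constants may depend on $\nu$, $T^*$ and the path. Transform the system by $\bphi_{t_1,t}$, where $t_1<T^*$ is chosen below, and call the transformed unknowns $\eta$ and $\bU$. Take $n\ge T^*$ in Proposition \ref{reg}. Then $\bU$ is uniformly continuous on $[t_1,T^*)\times\mt$. Moreover, on each ball of radius $\ell\le\ell_0$, it lies within mean distance $C\ell$ of an affine function of slope at most $C\log(1/\ell)$. The smooth change of variables preserves this property.

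Let $f^\star$ denote the Hardy--Littlewood maximal function. Sobolev's integral representation gives, for $k<m$ and polynomials $\pi$ of degree less than $m$,
\[
|\nabla^k(f-\pi)(x)|\lesssim\ell^{-k}\fint_{B_\ell(x)}|f-\pi|+\ell^{m-k}(\nabla^mf)^\star(x),
\]
cf.\ \cite{MS}. Put $X=1+(\nabla^4\eta)^\star$ and $Y=e+(\nabla^5\bU)^\star$. The choices $\ell=X^{-1/4}$ and $\ell=\ell_0Y^{-1/4}$ yield the pointwise bounds
\begin{equation}\label{pw}
|\nabla^a\eta|\lesssim X^{a/4}\quad(a\le4),\qquad|\nabla\bU|\lesssim\log Y,\qquad|\nabla^b\bU|\lesssim Y^{(b-1)/4}\quad(2\le b\le5).
\end{equation}
Similarly $\|\nabla\bU\|_\infty\lesssim\log(1/\ell)+\ell\|\nabla^2\bU\|_\infty$, and so $\|\nabla\bU\|_\infty\lesssim\log(e+\|\bU\|_{W^{4,2}})$.

The equation for $\bU$ has the form $\partial_t\bU=\eta^{-1}\mathbb A(t,y,\bU)\nabla^2\bU+\mathbf h$. Here $\mathbf h$ is a combination of $\nabla\eta$, $\nabla\bU$ and $\nabla\bU\otimes\nabla\bU$ with coefficients that are smooth in $(y,\eta,\bU)$. Choose $t_1$ close to $T^*$ and a fine partition of unity $(\zeta_i)$. Then on the support of $\zeta_i$ the operator $\mathbb A\nabla^2$ is as close as we wish to a constant operator $L_i=\Div(\mathbb A_i\nabla\,\cdot\,)$, with $\mathbb A_i$ of the type $\mathbb A_0$. For $|\alpha|=3$ the function $\mathbf z_{i\alpha}=\zeta_i\partial^\alpha\bU$ solves
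\[
\partial_t\mathbf z_{i\alpha}=\eta^{-1}\mathbb A\nabla^2\mathbf z_{i\alpha}+\mathbf h_{i\alpha}.
\]
The remainder is a sum of products of derivatives of $\eta$ and $\bU$ of total order at most five. Products containing no derivative of $\bU$ have order at most four, and are $\lesssim X$. Products of order five with exactly one differentiated factor $\bU$ carry $a\in\{1,2,3\}$ derivatives on $\eta$, and are $\lesssim X^{a/4}Y^{1-a/4}$. In all other products the exponents from \eqref{pw} add up to at most $3/4$, apart from logarithms. Hence $|\mathbf h_{i\alpha}|\le\omega Y+C_\omega X$ for every $\omega>0$.

Test with $-L_i\mathbf z_{i\alpha}$ and use $\|\nabla^2\mathbf z\|_2\lesssim\|L_i\mathbf z\|_2$. Choosing $\omega$ small and using the maximal theorem, we obtain
\[
\frac{\dd}{\dd t}\sum_{i,\alpha}\int\mathbb A_i\nabla\mathbf z_{i\alpha}:\nabla\mathbf z_{i\alpha}+c\|\nabla^5\bU\|_2^2\lesssim1+\|(\eta,\bU)\|_{W^{4,2}}^2 .
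\]
Next, differentiate the continuity equation four times. By \eqref{pw}, all terms other than the transport term are $\lesssim|\nabla\bU||\nabla^4\eta|+X+Y$. Thus
\[
\frac{\dd}{\dd t}\|\nabla^4\eta\|_2^2\lesssim(1+\|\nabla\bU\|_\infty)(1+\|\nabla^4\eta\|_2^2)+\|\nabla^4\eta\|_2\|\nabla^5\bU\|_2 .
\]
Let $\mathcal H$ be $e$ plus the sum of the two differentiated quantities. By interpolation, $\mathcal H$ is comparable to $1+\|(\eta,\bU)\|^2_{W^{4,2}}$. We have shown that $\mathcal H'\lesssim\mathcal H\log\mathcal H$. So $\mathcal H$ is bounded up to $T^*$, which contradicts \eqref{blow}.
\end{proof}

\section{Decay to equilibrium}\label{s4}

For functions with zero mean let $\|g\|_{-1}^2=\sum_{\xi\ne0}|\xi|^{-2}|\hat g(\xi)|^2$. This section proves the following result.

\begin{Proposition}\label{decay}
W.o.p.\ we have $\|\bV(t)-\bar\bV\|_2+\|\vr(t)-\bar\vr\|_{-1}\le e^{-c\nu t}$ for all $t\in[t_*/2,\tau)$.
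\end{Proposition}

\subsection{Mixing}
Let $\Pi_a$ be the orthogonal projection onto $a^\perp$. For $\xi\ne0$ put
\[
I_N(\xi)=\frac1{\#\mathcal K_N}\sum_{a\in\mathcal K_N}\frac{|\Pi_a\xi|^2}2\Big(\frac1{|\xi+a|^2}+\frac1{|\xi-a|^2}-\frac2{|\xi|^2}\Big),
\]
where the terms with $a$ parallel to $\xi$ are zero.

\begin{Lemma}\label{mix}
There are absolute constants $N_0,c$ such that $I_N(\xi)\le-c\min\{1,N^2|\xi|^{-2}\}$ for all $N\ge N_0$ and $\xi\neq0$.
\end{Lemma}

\begin{proof}
Write $\xi=Nz$ and $a=Nb$, and multiply the summand by $\max\{1,|z|^2\}$. The resulting functions of $b\in B_1$ are bounded uniformly in $z$. They are also equicontinuous outside balls of any fixed radius around $0$ and $\pm z$. For $|z|\le2$ both facts follow from $\Pi_bz=\Pi_b(z\pm b)$, and for $|z|\ge2$ they follow from Taylor's formula. So the Riemann sums converge, uniformly in $z$, to the mean over $B_1$. It remains to bound this mean by a negative constant.

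We have $|\Pi_bz|^2=|z|^2\sin^2\alpha$, where $\alpha$ is the angle between $b$ and $z$. The weight $\sin^2\alpha$ turns the angular measure of $S^2$ into that of $S^4$. The mean of the summand over $|b|=t$ is therefore $\frac23|z|^2(m-|z|^{-2})$, where $m$ is the mean of $|x|^{-2}$ over a sphere in $\R^5$ of radius $t$ whose centre has norm $|z|$. In $\R^5$ we have $\Delta|x|^{-2}=-2|x|^{-4}$. Hence $m<|z|^{-2}$, and $m-|z|^{-2}=-\frac15t^2|z|^{-4}+O(|z|^{-6})$ at infinity. The normalised mean over $B_1$ is thus a continuous negative function of $|z|$ with a negative limit at infinity. Its limit at zero is $-\frac23$, by dominated convergence.
\end{proof}

Let $g$ have zero mean and satisfy \eqref{law} with $\mathfrak s=0$. Apply It\^o's formula to its Fourier coefficients and add the contributions of each cosine and sine pair. The noise contributes $3\sum_\xi(\nu I_{N_0}+\ep^{-1}I_N)(\xi)|\hat g(\xi)|^2$ to the drift of $\|g\|_{-1}^2$. Lemma \ref{mix} and Young's inequality give
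\begin{equation}\label{drift}
\operatorname{drift}\|g\|_{-1}^2\le-c\nu\|g\|_{-1}^2+C\nu^{-1}\|J\|_2^2 .
\end{equation}

\subsection{Relative energy}
We now prove Proposition \ref{decay}, working on $[0,\tau)$. The fluctuation of the density is not small in $L^2$, so we subtract the velocity field that balances its pressure. With $\hat\mu=2\mu+\lambda$, let
\[
\mathcal B=\frac{(\gamma-1)\bar\vt}{\hat\mu(\bar\vt)}\nabla\Delta^{-1},\qquad\bZ=\mathcal B(\vr-\bar\vr),\qquad\bw=\bu-\bZ,\qquad\theta=\vt-\bar\vt,\qquad\Xi=1+|\nabla\bZ|.
\]
We abbreviate
\[
\mathsf X=\|\bw\|_2^2+\|\theta\|_2^2,\qquad\mathsf D=\|\nabla\bw\|_2^2+\|\nabla\theta\|_2^2,\qquad\mathsf Q=\|\vr-\bar\vr\|_{-1}^2 .
\]
By \eqref{boot} we have $\|\Div\bZ\|_\infty+\|\Xi\|_6\lesssim1$. Testing $\Delta\bZ=\nabla\Div\bZ$ with $|\bZ|^2\bZ$ gives $\int|\bZ|^2|\nabla\bZ|^2\lesssim\int|\bZ|^2|\nabla\bZ|$. Therefore $\|\Xi\bZ\|_2^2\lesssim\|\bZ\|_2^2\lesssim\mathsf Q$. Interpolating the $L^3$ norms of $\bw$ and $\theta$, we obtain
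\begin{equation}\label{low}
\|\Xi\bu\|_2^2+\|\Xi\theta\|_2^2\le\omega\mathsf D+C_\omega(\mathsf X+\mathsf Q)\qquad\text{for every }\omega>0 .
\end{equation}
We split the stress as $\mathbb T=\mathbb T_0+\mathbb T_1$, where $\mathbb T_0=\mathbb S(\bar\vt,\nabla\bZ)-(\gamma-1)\bar\vt\vr\,\mathbb I$. Then
\[
\Div\mathbb T_0=0,\qquad|\mathbb T_0|\lesssim\Xi,\qquad\mathbb T_1=\mathbb S(\vt,\nabla\bw)+O(\Xi|\theta|).
\]

Put $D_k=\bs_k\cdot\nabla$, $\mathcal B_k=[\mathcal B,D_k]$ and $\mathcal B_{kk}=[\mathcal B_k,D_k]$. With $\mathbf f=\bu\cdot\nabla\bZ-\mathcal B\Div(\vr\bu)$, the equations read
\begin{align*}
\dd\bw+\bu\cdot\nabla\bw\dt&=(\vr^{-1}\Div\mathbb T_1-\mathbf f)\dt+\sum_k\big(D_k\bw-\mathcal B_k(\vr-\bar\vr)\big)\circ\dd W_k,\\
\dd\vt+\bu\cdot\nabla\vt\dt&=\vr^{-1}\big(\Div(\kappa\nabla\vt)+\mathbb T:\nabla\bu\big)\dt+\sum_kD_k\vt\circ\dd W_k .
\end{align*}
The relative energy $\mathsf E=\int\vr\big(\frac12|\bw|^2+\theta-\bar\vt\log(\vt/\bar\vt)\big)$ is comparable to $\mathsf X$. It satisfies
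\begin{align*}
\dd\mathsf E={}&\int\Big(-\frac{\bar\vt}\vt\mathbb T_1:\nabla\bw-\frac{\bar\vt\kappa}{\vt^2}|\nabla\theta|^2+\frac\theta\vt\mathbb T_1:\nabla\bZ-\nabla\frac\theta\vt\cdot\mathbb T_0\bu-\vr\mathbf f\cdot\bw\Big)\dt\\
&-\sum_k\Big(\int\vr\bw\cdot\mathcal B_k(\vr-\bar\vr)\Big)\circ\dd W_k .
\end{align*}
Here we integrated the term $\frac\theta\vt\mathbb T_0:\nabla\bu$ by parts. By \eqref{korn}, \eqref{low} and $\|\mathbf f\|_2\lesssim\|\Xi\bu\|_2$, the first integral is at most $-c\mathsf D+C(\mathsf X+\mathsf Q)$. The It\^o correction of the second line is
\[
\frac12\sum_k\int\vr\Big(|\mathcal B_k(\vr-\bar\vr)|^2-\bw\cdot\mathcal B_{kk}(\vr-\bar\vr)\Big).
\]

Let $b$ be the symbol of $\mathcal B$, with $b(0)=0$, and let $\mathbf e\perp a$ be a unit vector. The commutator of $\mathcal B$ with $e^{ia\cdot x}\mathbf e\cdot\nabla$ is $e^{ia\cdot x}$ times the multiplier $i(\mathbf e\cdot\xi)(b(\xi+a)-b(\xi))$. A second commutator produces $(\mathbf e\cdot\xi)^2$ times a second difference of $b$. These multipliers are $\lesssim|a|/|\xi|$ and $\lesssim|a|^2/|\xi|$, respectively. For $|\xi|\ge4|a|$ this is Taylor's formula, and otherwise it follows from $|\mathbf e\cdot\xi|\le|\xi+ja|$ for all $j\in\mathbb Z$. Since $\sum_k\|\nabla\bs_k\|_\infty^2\lesssim\Lambda=\nu^{3/2+\delta}$, the correction is $\lesssim\Lambda(\mathsf Q+\mathsf Q^{1/2}\mathsf X^{1/2})$. Altogether,
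\begin{equation}\label{dE}
\operatorname{drift}\mathsf E\le-c\mathsf D+C\nu^{3/4}\mathsf X+C\nu^{9/4+2\delta}\mathsf Q .
\end{equation}

The field $\vr(\bV-\bar\bV)$ has zero mean. Put $\mathsf W=\|\vr(\bV-\bar\bV)\|_{-1}^2$. In the momentum flux we may replace $\mathbb T$ by $\mathbb T_1$. Then \eqref{drift} and \eqref{low} give
\begin{equation}\label{dW}
\operatorname{drift}\mathsf W\le-c\nu\mathsf W+C\nu^{-1}(\mathsf D+\mathsf X+\mathsf Q),\qquad
\operatorname{drift}\mathsf Q\le-c\nu\mathsf Q+C\nu^{-1}(\mathsf X+\mathsf Q).
\end{equation}
Moreover, the identities
\[
\int\vr|\bw|^2=\int\vr\bu\cdot\bw-\int\vr\bZ\cdot\bw,\qquad\int\vr\theta^2=\int\vr(V_4-\bar\vt)\theta-\frac12\int\vr|\bu|^2\theta
\]
show that $\mathsf X\lesssim(\mathsf W\mathsf D)^{1/2}+\mathsf Q$. Hence
\begin{equation}\label{coer}
\nu\mathsf X\lesssim\mathsf D+\nu^2\mathsf W+\nu\mathsf Q .
\end{equation}

Let $\mathsf Y=\mathsf E+c_1\nu\mathsf W+\nu^{3/2}\mathsf Q$, with a small constant $c_1>0$. By \eqref{dE} and \eqref{dW}, its drift is at most $-c(\mathsf D+\nu^2\mathsf W+\nu^{5/2}\mathsf Q)+C\nu^{3/4}\mathsf X$. By \eqref{coer} this is at most $-c_2\nu\mathsf Y$ for large $\nu$. So $e^{c_2\nu t}\mathsf Y$ is a non-negative local supermartingale on $[0,\tau)$, and its initial value is $O(\nu^{3/2})$. By the maximal inequality it stays below $e^{c_2\nu t_*/4}$ w.o.p. Since $\nu t_*=\nu^{1/10}$, Proposition \ref{decay} follows. \qed

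\section{The initial layer}\label{s5}

Proposition \ref{decay} gives no information for small times. There we use the small-scale noise.

\begin{Proposition}\label{layer}
W.o.p.\ we have, for all $t<\tau\wedge1$ and $x\in\mt$,
\begin{gather}
\mathcal N_0(t)+\osc_{\mathcal C_r(t,x)}\bV\lesssim\nu^{-1/30},\label{L1}\\
\dist\big(\bV(t,x),\conv\bV_0(\mt)\big)\lesssim\ep^{1/4}.\label{L2}
\end{gather}
\end{Proposition}

\subsection{Balance laws}
Let $\mathcal D=\mathbb S:\nabla\bu/\vt+\kappa|\nabla\vt|^2/\vt^2$ be the entropy production. The temperature $\vt=V_4-\frac12|\bu|^2$ is a concave function of $\bV$, and $H(\bV)=-\log\vt$ has a positive definite Hessian. Before $\tau$, the values of $\bV$ lie in a fixed compact convex set $\mathcal O\subset\{\vt>0\}$. For $\bc\in\mathcal O$, the function
\[
h_{\bc}=\vr\big(H(\bV)-H(\bc)-H'(\bc)(\bV-\bc)\big)
\]
is therefore comparable to $|\bV-\bc|^2$. Note that $H'(\bV)=(\bu/\vt,-1/\vt)$. By the chain rule, \eqref{law} holds in the following four cases:
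\[
\begin{array}{c|c|c}
g&J&\mathfrak s\\\hline
\vr&g\bu&0\\
\vr(\bV-\bc)&g\otimes\bu-\mathcal J&0\\
\vr\big((\gamma-1)\log\vr-\log\vt\big)&g\bu+\kappa\nabla\vt/\vt&\mathcal D\\
h_{\bc}&g\bu-(H'(\bV)-H'(\bc))\mathcal J&\mathcal D-(\gamma-1)\vr\Div\bu
\end{array}
\]
In all cases $|g|\lesssim1$ and $|J|\lesssim1+\mathcal D^{1/2}$. In the last case also $|J|\lesssim h_{\bc}^{1/2}(1+\mathcal D^{1/2})$. Integrating the third law and using \eqref{korn}, we get
\begin{equation}\label{total}
\int_0^\tau\!\!\int_{\mt}\big(\mathcal D+|\nabla\bV|^2\big)\lesssim1 .
\end{equation}

We now remove only the large-scale noise. Compose all fields with $\bpsi_{s_0,t}$, where $s_0\ge0$ is deterministic and $t\ge s_0$. We keep the same letters and put $\bA=(\nabla\bpsi_{s_0,t})^{-1}$. Writing the small-scale noise in It\^o form, we find for test functions $\Gamma$
\begin{equation}\label{weak}
\int g\Gamma\,\Big|_{s_0}^t=\int_{s_0}^t\!\int\Big(g\big(\partial_s\Gamma+\ep^{-1}\Div(\bA\bA^\top\nabla\Gamma)\big)+J\cdot\bA^\top\nabla\Gamma-\mathfrak s\Gamma\Big)+\mathcal M_t .
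\end{equation}
The martingale $\mathcal M$ is stopped at $\tau$. By \eqref{bessel},
\begin{equation}\label{qv}
\dd\langle\mathcal M\rangle\lesssim\ep^{-1}\min\big\{N^{-3}\|g\bA^\top\nabla\Gamma\|_2^2,\ \|g\bA^\top\nabla\Gamma\|_1^2\big\}\dt .
\end{equation}
If $s_0=0$, then \eqref{weak} extends to negative times. There we take $J=\ep^{-1}\nabla g$, $\mathfrak s=0$ and no martingale. This flux is $O(\ep^{-1})$, and it is $O(\ep^{-1}h_{\bc}^{1/2})$ for $g=h_{\bc}$.

\subsection{Decay of oscillations}
We prove \eqref{L1}. Let $L_1=\nu^{-2/3}$. If $t_0<\tau\wedge1$ belongs to $[jL_1^2,(j+1)L_1^2)$, we use the coordinates above with $s_0=\max\{(j-1)L_1^2,0\}$. For $y_0\in\mt$ and $L\le L_1$ define
\[
\mathcal E(L)=\min_{\bc}\Big(\fint_{t_0-\ep L^2}^{t_0}\fint_{B_L(y_0)}|\bV-\bc|^2\Big)^{1/2}.
\]
The minimiser is a mean value of $\bV$, so it lies in $\mathcal O$. We claim that w.o.p., for all $t_0,y_0$, all $\beta\le\frac14$ and all $L\in[\ep^{-3}N^{-1},L_1]$,
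\begin{equation}\label{camp}
\mathcal E(\beta L)\lesssim\big(\beta+\beta^{-5/2}\ep^{1/2}\log\nu\big)\,\mathcal E_*,\qquad\mathcal E_*:=\mathcal E(L)+\nu^{-1/2}.
\end{equation}

\emph{Step 1: rescaling and the martingales.} Substitute $(t_0+\ep L^2t,\,y_0+Ly)$ for $(t,y)$. Until the end of Step 3, $\nabla$ refers to the new variables. If $\Gamma$ vanishes near the parabolic boundary of $P_1$, we can freeze $\bA$ in the second order term of \eqref{weak} by means of \eqref{F2}. This gives
\begin{equation}\label{sweak}
\begin{aligned}
\int g\Gamma(t)={}&\int_{-1}^t\!\int\Big(g(\partial_s+\Delta)\Gamma+\ep LJ\cdot\bA^\top\nabla\Gamma-\ep L^2\mathfrak s\Gamma\Big)\\
&+O\Big(\nu^{-1/12}\|g\|_{L^1(P_1)}\sup_s\|\Gamma(s)\|_{C^2}\Big)+\mathcal M_t .
\end{aligned}
\end{equation}
Fix such a cut-off function $\zeta$, with $0\le\zeta\le1$ and $\zeta=1$ on $P_{1/2}$. Let $K$ be the heat kernel of $\R^3$. We shall use only $\Gamma=\zeta^2$ and
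\[
\Gamma_z(s,y)=\zeta^2(s,y)\,K(t+\ep^2-s,x-y),\qquad z=(t,x)\in P_{1/4},\quad s\le t+\ep^2/2 .
\]
W.o.p., for all these test functions, all parameters and all upper limits $t$,
\begin{equation}\label{mart}
|\mathcal M_t|\lesssim\log\nu\,\Big[\Big(\int_{-1}^t\min\big\{(NL)^{-3}\|g\nabla\Gamma\|_2^2,\ \|g\nabla\Gamma\|_1^2\big\}\,\dd s\Big)^{1/2}+\nu^{-2}\Big].
\end{equation}
To see this, first fix $j$ and $(t_0,y_0,L,z,\bc)$. Each component of $\mathcal M$ is a Brownian motion $B$ evaluated at its quadratic variation, which is bounded by \eqref{qv} and is at most $\nu^C$. The inequality $|B_s|\le\log\nu\,(s^{1/2}+\nu^{-2})$ holds for all $s\le\nu^C$ outside an event of probability $O(e^{-c\log^2\nu})$. So w.o.p.\ \eqref{mart} holds for all $j$ and on any fixed parameter net of polynomial size. Now $g$ and $\Gamma$ are Lipschitz functions of the parameters, with values in $L^\infty$ and $C^2$ and with constants $\nu^C$. If we express $\mathcal M$ through the other terms of \eqref{weak} and use \eqref{total}, we see that $\mathcal M$ is Lipschitz in the parameters as well, with a constant $\nu^C$. A sufficiently fine net gives \eqref{mart} in general.

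From now on $\bc$ is the minimiser in $\mathcal E(L)$.

\emph{Step 2: energy inequality.} Take $g=h_{\bc}$ and $\Gamma=\zeta^2$, and let $S=\sup_t\int\zeta^2h_{\bc}$. Since $\|h_{\bc}\nabla\zeta^2\|_1^2\lesssim S\int_{B_1}h_{\bc}$, the martingale is at most $\frac14S+C\mathcal E_*^2\log^2\nu$. The flux term is bounded by a multiple of $\int_{P_1}\zeta h_{\bc}^{1/2}(\ep|\nabla\bV|+L)$. The term containing $\Div\bu$ is bounded by a multiple of $\ep L\int_{P_1}\zeta^2|\nabla\bV|$. Apply \eqref{korn} in the original coordinates to the velocity part of $\zeta(\bV-\bc)$. This shows that the term containing $\mathcal D$ controls $\ep\int_{P_1}\zeta^2|\nabla\bV|^2$ up to $C\mathcal E_*^2$; for negative original times we simply use $|\nabla\bV|\lesssim L$. Young's inequality now gives
\begin{equation}\label{scacc}
\ep^{1/2}\|\zeta\nabla\bV\|_{L^2(P_1)}\lesssim\mathcal E_*\log\nu .
\end{equation}

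\emph{Step 3: comparison with the heat equation.} Take $g=\vr(\bV-\bc)$ and $\Gamma=\Gamma_z$. The left-hand side of \eqref{sweak} is
\[
[g](z)=\int\zeta^2g(t,y)K(\ep^2,x-y)\,\dd y .
\]
Write $[g]=f_g+e_g$, where
\[
f_g(z)=\int_{-1}^t\!\int g\,(\partial_s+\Delta)\Gamma_z=\int_{-1}^t\!\int g\big(K(\partial_s+\Delta)\zeta^2+2\nabla\zeta^2\cdot\nabla_yK\big).
\]
The integrand vanishes on $P_{1/2}$. Outside $P_{1/2}$ the kernel and its derivatives are bounded, and they are $O(e^{-c/\ep^2})$ at $s=t$. Hence $f_g$ is bounded and Lipschitz on $P_{1/4}$, with norm $\lesssim\mathcal E_*$.

The remainder $e_g$ has three parts.
\begin{itemize}
\item The flux part is a space-time convolution of the integrable kernels $K$ and $\nabla K$ with functions bounded by $C\zeta(\ep|\nabla\bV|+L)$. By \eqref{scacc}, its $L^2$ norm is $\lesssim\ep^{1/2}\mathcal E_*\log\nu$.
\item The freezing error is $\lesssim\nu^{-1/12}\ep^{-5}\mathcal E_*\le\ep^{1/2}\mathcal E_*$.
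\item The martingale is $\lesssim\log\nu\,\big((NL)^{-3/2}\ep^{-4}\mathcal E_*+\nu^{-2}\big)$ by \eqref{mart}, and $NL\ge\ep^{-3}$.
\end{itemize}
Thus $\|e_g\|_{L^2(P_{1/4})}\lesssim\ep^{1/2}\mathcal E_*\log\nu$. In the same way $[\vr]=f_\vr+e_\vr$, with the same bounds but with $1$ in place of $\mathcal E_*$.

On $P_{1/4}$ we have $\frac1{2M}\le[\vr]\le M$, and $\bc+[g]/[\vr]$ is a weighted mean of $\bV$ on the scale $\ep$. So \eqref{scacc} gives
\[
\big\|\bV-\bc-[g]/[\vr]\big\|_{L^2(P_{1/4})}\lesssim\ep\|\nabla\bV\|_{L^2(P_{1/2})}+e^{-c/\ep^2}\lesssim\ep^{1/2}\mathcal E_*\log\nu .
\]
Let $d$ be the point of $[\frac1{2M},M]$ nearest to $f_\vr(0)$. On $P_\beta$ we have
\[
\big|[g]/[\vr]-f_g(0)/d\big|\lesssim\beta\mathcal E_*+|e_g|+\mathcal E_*|e_\vr| .
\]
The last two estimates prove \eqref{camp}.

\emph{Step 4: iteration.} Fix $\beta$ small and then take $\nu$ large. Then \eqref{camp} becomes $\mathcal E(\beta L)\le\beta^{1/2}(\mathcal E(L)+\nu^{-1/2})$. Starting from $\mathcal E(L_1)\lesssim1$, we reach a scale $L_0\in[\beta\ep^{-3}N^{-1},\ep^{-3}N^{-1}]$ with
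\[
\mathcal E(L_0)\lesssim(L_0/L_1)^{1/2}+\nu^{-1/2}\lesssim\ep^{-3/2}\nu^{-1/24}.
\]
Given $x_0$, choose $y_0=\bpsi_{t_0,s_0}(x_0)$. By \eqref{F2} and \eqref{F3}, the cylinder defining $\mathcal E(L_0)$ contains $\mathcal C_r(t_0,x_0)$. Since $L_0/r\le\ep^{-4}$, we obtain
\[
\mathcal N_0(t_0)\lesssim r+\ep^{-10}\ep^{-3/2}\nu^{-1/24}\lesssim\nu^{-1/30}.
\]
By \eqref{F1}, any two points of $\mathcal C_r(t_0,x_0)$ are joined by a bounded number of cylinders of radius $r/2$ whose top times are at most $t_0$. So \eqref{R1} completes the proof of \eqref{L1}.

\subsection{An approximate maximum principle}
We prove \eqref{L2}. Let $\chi\ge0$ be a smooth radial function supported in $B_1$ with integral one, and put $\chi_\ell=\ell^{-3}\chi(\cdot/\ell)$. Let $L=\ep^{-1}N^{-1}$. Fix $t_0\in r^2\mathbb N_0\cap[0,1]$ and a point $x_0$ of an $r$-net of $\mt$. Take $s_0=0$, and let $\Gamma\ge0$ solve the backward equation
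\[
\partial_s\Gamma+\ep^{-1}\Div(\bA\bA^\top\nabla\Gamma)=0\quad\text{on }[0,t_0],\qquad\Gamma(t_0)=\chi_L(\bpsi_{t_0}-x_0).
\]
This function depends on the future of the large-scale noise. It is still admissible in \eqref{weak}, because the transformed equation contains only stochastic integrals against the small-scale Brownian motions. These remain Brownian motions when the entire path of $\bpsi$ is added to the initial $\sigma$-field.

We have $\int\Gamma=1$. Differentiating $\int\Gamma^2$ and $\int\Gamma\log\Gamma$ in time, and using that $\bpsi_{t_0}$ preserves measure, we obtain
\[
\int_0^{t_0}\!\!\int|\bA^\top\nabla\Gamma|^2\lesssim\ep L^{-3},\qquad\int_0^{t_0}\!\!\int\frac{|\bA^\top\nabla\Gamma|^2}{\Gamma}\lesssim\ep\log\nu .
\]
No bound on $\bA$ is needed here. By \eqref{qv}, $\langle\mathcal M\rangle\lesssim(NL)^{-3}=\ep^3$. So w.o.p.\ $|\mathcal M_{t_0}|\le\ep$ for all $t_0,x_0$ and for the first three balance laws, where we take $\bc=0$. Put $\mathcal I=\int_0^{t_0}\!\int\Gamma\mathcal D$. If $t_0<\tau$, the Cauchy--Schwarz inequality bounds the flux term in \eqref{weak} by $C(\ep\log\nu)^{1/2}(1+\mathcal I)^{1/2}$. The third law now gives $\mathcal I\lesssim1$. The first two laws then give, in the original coordinates,
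\[
\big(\chi_L*(\vr,\vr\bV)\big)(t_0,x_0)=\int\Gamma(0)\,(\vr_0,\vr_0\bV_0)+O\big((\ep\log\nu)^{1/2}\big).
\]
Dividing, we see that a weighted mean of $\bV(t_0)$ over $B_L(x_0)$ lies within $C\ep^{1/4}$ of $\conv\bV_0(\mt)$.

Finally, let $t<\tau\wedge1$ and $x\in\mt$. Choose $t_0\in[t-r^2,t]$, and choose $x_0$ within distance $r$ of $\bphi_{t,t_0}(x)$. By \eqref{L1}, $\bV(t,x)$ differs from every value of $\bV(t_0)$ on $B_L(x_0)$ by at most $C(L/r)\nu^{-1/30}=C\ep^{-2}\nu^{-1/30}\le\ep^{1/4}$. This proves \eqref{L2} and Proposition \ref{layer}. \qed

\section{Proof of Theorem \ref{main}}\label{s6}

We fix a path for which Lemma \ref{flow} and Propositions \ref{decay} and \ref{layer} hold. It remains to control the density.

\subsection{The effective viscous flux}
A \emph{particle path} is a curve $x_t=\bphi_t(y_t)$, where $\dot y_t=(\nabla\bphi_t(y_t))^{-1}\bu(t,x_t)$. Every point of $[0,\tau)\times\mt$ lies on such a path, and along it
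\begin{equation}\label{char}
\frac{\dd}{\dd t}\log\vr(t,x_t)=-\Div\bu(t,x_t).
\end{equation}
With $\bar p=(\gamma-1)\bar\vr\bar\vt$ and $m(t)=\hat\mu(\vt(t,x_t))$, we define the normalised flux
\[
F(t)=\Div\bu(t,x_t)-\frac{p(t,x_t)-\bar p}{m(t)} .
\]

\begin{Proposition}\label{flux}
Let $I\subset[0,n+1]\cap[0,\tau)$ be a compact interval. Put $\mathcal N=\sup_I\mathcal N_n$ and $\mathcal U=\sup_I\|\bu\|_\infty$, and assume that $\mathcal N\le\alpha_n$. Then, along every particle path,
\[
\Big|\int_IF\dt\Big|\lesssim r_n+|I|\,\frac{\mathcal U+\alpha_n\mathcal N}{r_n}+\int_I\|\chi_{r_n/16}*(p-\bar p)\|_\infty\dt .
\]
\end{Proposition}

\begin{proof}
\emph{Step 1: decomposition into scales.} The function $\chi_{\ell/2}-\chi_\ell$ is radial and has integral zero. By Newton's theorem it equals $\Div\bG_\ell$ for a gradient field $\bG_\ell$ that is supported in $B_\ell$ and satisfies $|\nabla^k\bG_\ell|\lesssim\ell^{-2-k}$. Let $\mathbb T_*(t,y)=\mathbb S(\vt(t,x_t),\nabla\bu(t,y))-p(t,y)\mathbb I$. As $\bG_\ell$ is a gradient, integration by parts gives
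\[
F_\ell(t):=\frac1{m(t)}\int\mathbb T_*:\nabla\bG_\ell(y-x_t)\,\dd y=\Big[(\chi_{\ell/2}-\chi_\ell)*\Big(\Div\bu-\frac{p-\bar p}{m(t)}\Big)\Big](x_t).
\]
We sum over $\ell=2^{-j}r_n$ with $j\ge4$. The series converges uniformly on $I$, because the solution is smooth, and
\begin{equation}\label{lowpart}
\Big|F-\sum_\ell F_\ell\Big|\lesssim\frac{\mathcal U}{r_n}+\|\chi_{r_n/16}*(p-\bar p)\|_\infty .
\end{equation}

\emph{Step 2: freezing in time.} Fix $\ell$ and put $a_\ell=\alpha_n(\ell/r_n)^{1/4}$. Divide $I$ into at most $1+|I|/(r_n\ell)$ intervals $[s,s']$ of length at most $r_n\ell$. On $[s,s']$ we use the test function
\[
\Phi(t,y)=\bG_\ell\big(\bphi_{t,s}(y)-\bphi_{t,s}(x_t)\big).
\]
In the coordinates \eqref{tlaw} based at time $s$, this is the fixed function $\bG_\ell$ translated along a $C^1$ curve. It can therefore be differentiated in time. The transformed momentum equation gives
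\begin{equation}\label{test}
\frac{\dd}{\dd t}\int\vr\bu\cdot\Phi=-\int\mathbb T:\nabla\Phi+\int\vr\bu\cdot\nabla\bG_\ell(\cdots)\big[(\nabla\bphi_{t,s}\,\bu)(y)-(\nabla\bphi_{t,s}\,\bu)(x_t)\big]\dd y,
\end{equation}
where $(\cdots)$ is the argument of $\bG_\ell$ in $\Phi$. By \eqref{F1}, $\Phi$ is supported in $B_{2\ell}(x_t)$, and
\[
|\Phi-\bG_\ell(\cdot-x_t)|\lesssim a_\ell\ell^{-2},\qquad|\nabla\Phi-\nabla\bG_\ell(\cdot-x_t)|\lesssim a_\ell\ell^{-3}.
\]
By \eqref{R1} and $|\nabla^2\bphi_{t,s}|\lesssim N\le r_n^{-1}$, the last integral in \eqref{test} is $\lesssim\mathcal U(\ell/r_n)^{1/2}$.

The particle moves with bounded speed relative to the flow. So during $[s,s']$ it stays in the cylinder of radius $(r_n\ell)^{1/2}$ with top $(s',x_{s'})$. Thus \eqref{R1} and $\mathcal N\le\alpha_n$ give $|m(t)-m(s)|\lesssim a_\ell$. They also give $|\mathbb T-\mathbb T_*|\lesssim a_\ell|\nabla\bu|$ on $B_{2\ell}(x_t)$.

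Put $b_\ell(t)=m(t)^{-1}\int\vr\bu\cdot\bG_\ell(y-x_t)\,\dd y$, so that $|b_\ell|\lesssim\ell\,\mathcal U$. Dividing \eqref{test} by $m(s)$ and integrating, we obtain
\begin{equation}\label{piece}
\Big|\int_s^{s'}\!F_\ell\dt+b_\ell(s')-b_\ell(s)\Big|\lesssim a_\ell\ell\,\mathcal U+a_\ell\int_s^{s'}\!\!\fint_{B_{2\ell}(x_t)}(1+|\nabla\bu|)+(s'-s)\,\mathcal U\Big(\frac\ell{r_n}\Big)^{1/2}.
\end{equation}

\emph{Step 3: summation.} If $t,t_0\in I$ and $t_0-\ell^2\le t\le t_0$, then $\{t\}\times B_{2\ell}(x_t)\subset\mathcal C_{5\ell}(t_0,x_{t_0})$. Cover $I$ by intervals of length $\ell^2$. Then \eqref{R1} and $\mathcal N\ge r_n$ yield
\[
\int_I\fint_{B_{2\ell}(x_t)}(1+|\nabla\bu|)\lesssim(|I|+\ell^2)\frac{\mathcal N}{r_n}\log\frac{r_n}\ell .
\]
When we add \eqref{piece} over the intervals $[s,s']$, the terms $b_\ell$ telescope. Hence
\[
\Big|\int_IF_\ell\dt\Big|\lesssim\ell+\Big(\frac\ell{r_n}\Big)^{1/4}\log\frac{r_n}\ell\;|I|\,\frac{\mathcal U+\alpha_n\mathcal N}{r_n}.
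\]
This is summable over the dyadic scales $\ell$. Together with \eqref{lowpart} it proves the proposition.
\end{proof}

\subsection{Conclusion}
Let $t\in[t_*,\tau)\cap[n,n+1]$. Since $\nu t\ge\nu^{1/10}$ and $r_n^{-1}\le\nu e^t$, any fixed power of $r_n^{-1}$ is absorbed by $e^{-c\nu t}$ after decreasing $c$. Proposition \ref{decay} therefore gives $\mathcal N_n(t)\le2r_n$. By \eqref{R1}, for every $\ell\le r_n/2$,
\[
\|\bV(t)-\bar\bV\|_\infty\lesssim(\ell/r_n)^{1/2}+\ell^{-3/2}\|\bV(t)-\bar\bV\|_2 .
\]
Also $\|\chi_{r_n/16}*(\vr-\bar\vr)\|_\infty\lesssim r_n^{-5/2}\|\vr-\bar\vr\|_{-1}$. Optimising in $\ell$, we conclude that
\begin{equation}\label{late}
\|\bV(t)-\bar\bV\|_\infty+\|\chi_{r_n/16}*(p(t)-\bar p)\|_\infty\le e^{-c\nu t}.
\end{equation}
This gives (b) on $[0,\tau)$. Since $\bar\bV\in\conv\bV_0(\mt)$, \eqref{late} and \eqref{L2} give (a) on $[0,\tau)$.

We apply Proposition \ref{flux} in two ways.
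\begin{itemize}
\item If $I\subset[0,t_*]$, we take $n=0$. Then $\mathcal N\le\alpha_0$ by \eqref{L1}, and $|\int_IF|\lesssim r+t_*/r\lesssim\nu^{-3/20+\delta}\le\alpha_0$.
\item If $I\subset[t_*,\infty)\cap[n,n+1]$, then $\mathcal N\le2r_n\le\alpha_n$, and \eqref{late} gives $|\int_IF|\lesssim\alpha_n$.
\end{itemize}
Put $\tilde F=F+(\gamma-1)\vr(\vt-\bar\vt)/m$, evaluated along the particle path. We sum the bounds above over $n$. For the added term we use \eqref{boot} before $t_*$ and \eqref{late} afterwards. This gives
\begin{equation}\label{Fint}
\Big|\int_s^t\tilde F\Big|\lesssim\ep^{1/4}e^{-s/2}\qquad\text{for all }0\le s\le t<\tau .
\end{equation}

Let $z(t)=\log(\vr(t,x_t)/\bar\vr)$. By \eqref{char},
\[
z'=-kz-\tilde F,\qquad k=\frac{\bar p}{m}\,\frac{e^z-1}{z},
\]
and $c\le k\le C$ by \eqref{boot}. Fix $t<\tau$ and put $G(s)=\int_s^t\tilde F$. Then $(z-G)'=-k(z-G)-kG$ and $G(t)=0$. We may assume $c<\frac12$. Duhamel's formula and \eqref{Fint} give
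\[
|z(t)|\le\big(|z(0)|+C\ep^{1/4}\big)e^{-ct}.
\]
This is (c) on $[0,\tau)$.

For large $\nu$, (a) and (c) imply that on $[0,\tau)$
\[
\tfrac12R^{-3}\le\vr\le2R^3,\qquad\tfrac12R^{-1}\le\vt\le2R^2,\qquad|\bu|\le2R .
\]
By \eqref{L1} and \eqref{late}, the oscillation in \eqref{boot} is at most $\omega_0/2$. So all conditions in \eqref{boot} hold with a uniform margin, and continuity gives $\tau=T^*$. Proposition \ref{cont} then shows that $T^*=\infty$. The three events used above hold with overwhelming probability, and Theorem \ref{main} is proved. \qed

\end{document}
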